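\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\bphi}{\boldsymbol\varphi}
\newcommand{\bpsi}{\boldsymbol\psi}
\newcommand{\bu}{{\bf u}}
\newcommand{\bv}{{\bf v}}
\newcommand{\bw}{{\bf w}}
\newcommand{\bU}{{\bf U}}

\begin{document}

\title[Blow-up of the effective viscosity in 3D]{Blow-up of the effective viscosity when suspended rigid spheres approach close packing in 3D Stokes flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stress in the narrow regions between rigid particles makes a concentrated suspension very viscous. We determine the order of this effect for a random suspension at every concentration. Let $N$ equal spheres be placed uniformly at random, without overlap, in a three-dimensional container, at volume fraction $\lambda<\lambda_*=\pi/\sqrt{18}$. For any smooth nonrigid boundary velocity, with probability tending to one as $N\to\infty$, the relative increase of the viscosity lies between two absolute multiples of $\lambda/(\lambda_*-\lambda)$. This is the blow-up rate that Frankel and Acrivos predicted from a periodic model. No separation between the particles, or between the particles and the wall, is imposed. A lower bound of order $(\lambda_*-\lambda)^{-1}$ holds for every arrangement of sufficiently small spheres. We also obtain the order of the osmotic pressure, and prove the generalized Stokes--Einstein relation up to absolute constants.
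\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background and Problem Formulation}\label{ss:back}
When a rigid particle in a viscous fluid nearly touches another particle or the wall, the stress between them is large. In a concentrated suspension this happens next to every particle, and one measures the accumulated effect: the viscosity of the mixture diverges as the volume fraction $\lambda$ of the particles tends to its largest value. The purpose of this paper is to find the rate of this divergence in dimension three, for random and for arbitrary arrangements of equal spheres.

Much is known about a single narrow region. Ammari, Kang, Kim and Yu \cite{AKKY} treated two circular cylinders, and Li and Xu \cite{LX} treated two convex particles in three dimensions. Li, Xu and Zhang \cite{LXZ}, whose work is our starting point, studied a particle at distance $\varepsilon$ from the wall. In their estimates the resistance to squeezing has order $\varepsilon^{-1}$, while the resistance to sliding and rolling has order $|\ln\varepsilon|$. Higher derivatives were estimated by Dong, Li, Teng and Zhang \cite{DLTZ}. These results concern one or two particles with a prescribed gap.

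For many particles, the dilute regime is governed by Einstein's formula and its corrections; see \cite{NS,GH,GHo} and the references there. For the concentrated regime, Frankel and Acrivos \cite{FA} added up the dissipation in the gaps of a periodic array, and predicted in 1967 that the viscosity is inversely proportional to the distance from $\lambda$ to its maximal value. Nunan and Keller \cite{NK} computed the asymptotics for cubic lattices. Marrucci and Denn \cite{MD} argued that this singularity depends on the regularity of the array, and simulations of amorphous configurations \cite{SB} suggest a weaker one. Berlyand, Borcea and Panchenko \cite{BBP} justified a network approximation for disordered arrays in which the gaps between neighbors are assumed to be of a given small order. Even then the rate depends on the rigidity of the network \cite{BP,BGN}. For stationary random suspensions, the effective viscosity is known to be finite under moment conditions on the gaps, by Duerinckx \cite{Du}, or on the clusters of close particles, by Duerinckx and Gloria \cite{DG}. To our knowledge, the rate of divergence was not known for the standard random model, in which all nonoverlapping configurations are equally likely, nor was the optimal lower bound over all arrangements.

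Let $D\subset\R^3$ be a bounded domain with smooth boundary. A \emph{configuration} consists of $N\ge2$ balls $D_i=B_r(x_i)$ whose closures are disjoint and contained in $D$. Set
$$\Omega:=D\setminus\bigcup_{i=1}^N\overline D_i,\qquad \lambda:=\frac{4\pi Nr^3}{3|D|},\qquad \lambda_*:=\frac{\pi}{\sqrt{18}}.$$
Write $e(\bu)=\frac12(\nabla\bu+(\nabla\bu)^{\rm T})$ and $\sigma[\bu,p]=2\mu e(\bu)-p\mathbb I$, and let $\Psi$ be the space of rigid displacements. The particles are free of force and torque, so the flow solves
\begin{equation}\label{stokes}
\begin{cases}
\nabla\cdot\sigma[\bu,p]=0,\quad\nabla\cdot\bu=0&\text{in }\Omega,\\
\bu|_+=\bu|_-&\text{on }\partial D_i,\\
e(\bu)=0&\text{in }D_i,\\
\int_{\partial D_i}\bpsi\cdot\sigma[\bu,p]\nu=0&\text{for all }\bpsi\in\Psi,\ 1\le i\le N,\\
\bu=\bphi&\text{on }\partial D.
\end{cases}
\end{equation}
We assume that $\bphi$ is smooth, that $\int_{\partial D}\bphi\cdot\nu=0$, and that $\bphi$ is not the trace of a rigid displacement. The solution $\bu$ minimizes $\E[\bv]:=\int_D|e(\bv)|^2$ over
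$$\mathcal A[\bphi]:=\{\bv\in H^1(D;\R^3):\ \nabla\cdot\bv=0,\ e(\bv)=0\text{ in each }D_i,\ \bv=\bphi\text{ on }\partial D\}.$$
The power spent at the wall is
\begin{equation}\label{power}
\int_{\partial D}\bphi\cdot\sigma[\bu,p]\nu=2\mu\,\E[\bu].
\end{equation}
Let $(\bU,q)$ be the Stokes flow in $D$ with the same boundary data and no particles. The \emph{effective viscosity} is the viscosity of the pure fluid that would consume the same power:
$$\mu_{\rm eff}:=\mu\,\frac{\E[\bu]}{\E[\bU]}.$$

In the \emph{random suspension} at volume fraction $\lambda\in(0,\lambda_*)$, the radius $r$ is determined by $N$ and $\lambda$, and $(x_1,\dots,x_N)$ is uniformly distributed on the set of configurations. This set is nonempty for large $N$. The law is the equilibrium law of hard spheres, and $\mu_{\rm eff}$ is then called the high-frequency viscosity. An event holds \emph{with high probability} if its probability tends to one as $N\to\infty$ with $D,\bphi,\lambda$ fixed.

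The letters $C$ and $c$ denote positive \emph{absolute} constants, and $a\asymp b$ means $cb\le a\le Cb$. A constant $C_D$ may depend on $D$. A constant $C_0$ may depend on $D,\bphi,\lambda$, but not on $N$.

\subsection{Upper and Lower Bounds of $\mu_{\rm eff}$ for Random Suspensions}
Our main result covers the whole range from the dilute limit to close packing.

\begin{theorem}\label{thm1}
There is an absolute constant $C$ with the following property. Let $D$ and $\bphi$ be as in Section \ref{ss:back}, and let $0<\lambda<\lambda_*$. Then the random suspension satisfies, with high probability,
\begin{equation}\label{main}
\frac1C\,\frac{\lambda}{\lambda_*-\lambda}\le\frac{\mu_{\rm eff}}{\mu}-1\le C\,\frac{\lambda}{\lambda_*-\lambda}.
\end{equation}
\end{theorem}

\begin{remark}
The upper bound cannot be obtained by summing the two-particle resistances. The gaps have a positive probability density at zero, so the sum of their inverses has infinite mean. We let a particle and its nearest neighbor move as one rigid body when that is cheaper. The cost is then governed by the \emph{second} smallest gap of each particle. An integration by parts in the particle positions bounds its inverse by the osmotic pressure; see Proposition \ref{prop:random}.
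\end{remark}

\subsection{Lower Bounds for Arbitrary Configurations}
The lower bound near $\lambda_*$ needs no randomness and no hypothesis on the arrangement. Set
$$[\bphi]:=\inf\big\{\|e(\bv)\|_{L^1(D)}:\ \bv\in H^1(D;\R^3),\ \bv=\bphi\text{ on }\partial D\big\}.$$
This number is positive, because $\int_D\sigma[\bU,q]:e(\bv)=2\mu\E[\bU]$ for every such $\bv$. If $\bphi=Ex$ with $E$ symmetric and trace-free, then $[\bphi]=|E||D|$.

\begin{theorem}\label{thm2}
For every configuration, the solution of \eqref{stokes} satisfies
\begin{equation}\label{univ}
\E[\bu]\ge\frac{c\,[\bphi]^2}{|D|\,(\lambda_*-\lambda+C_Dr)}.
\end{equation}
In particular, $\mu_{\rm eff}\ge c\mu/(\lambda_*-\lambda+C_Dr)$ when $\bphi=Ex$. For general $\bphi$, the Cauchy stress on the wall satisfies
$$\inf_{a\in\R}\|\sigma[\bu,p+a]\nu\|_{L^1(\partial D)}\ge\frac{c\mu\,[\bphi]^2}{\|\bphi\|_{L^\infty}|D|\,(\lambda_*-\lambda+C_Dr)}.$$
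\end{theorem}

By Theorem \ref{thm1}, the order in \eqref{univ} is optimal. The proof rests on a linear stability estimate for the densest sphere packings, Proposition \ref{prop:kepler}. We derive it from the local theorem by which Hales \cite{Ha} proved the Kepler conjecture.

\subsection{Osmotic Pressure and the Stokes--Einstein Relation}
Let $\Pi(\lambda)$ be the thermodynamic, or osmotic, pressure of unit hard spheres at unit temperature. Its definition is recalled in Section \ref{sec:random}. The mobility matrix $M_i$ maps a force applied to $D_i$ to the velocity of its center, when the wall is at rest and all other forces and all torques vanish. We have
$$\|M_i\|=\sup_{0\ne\bv\in\mathcal A[0]}\frac{|\bv(x_i)|^2}{2\mu\E[\bv]},\qquad\text{and we set}\quad M:=\frac1N\sum_{i=1}^N\|M_i\|.$$
At unit temperature, $M$ is within a factor of three of the short-time self-diffusion coefficient.

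\begin{theorem}\label{thm3}
Let $D$, $\bphi$ and $\lambda$ be as in Theorem \ref{thm1}. Then:

(i) $\Pi(\lambda)\asymp\lambda/(\lambda_*-\lambda)$. Hence $\mu_{\rm eff}/\mu-1\asymp\Pi(\lambda)$ with high probability.

(ii) With high probability, $\mu rM\asymp\lambda_*-\lambda$, and hence $\mu_{\rm eff}\,rM\asymp1$.
\end{theorem}

The order in (i) is that of the free-volume equation of state; see Salsburg and Wood \cite{SW} and Fisher \cite{Fi}. Relations of this type between viscosity, pressure and self-diffusion appear in Brady's theory of concentrated dispersions \cite{Br}.

\begin{remark}
We determine orders of magnitude. We do not prove that $\mu_{\rm eff}$ has a limit as $N\to\infty$, and our constants are not explicit. Theorem \ref{thm1} concerns the equilibrium law. It does not describe the metastable amorphous states that jam near $\lambda=0.64$, or configurations produced by prolonged shearing.
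\end{remark}

Section \ref{sec:neck} contains the estimates in the narrow regions and the construction of the auxiliary functions. Section \ref{sec:packing} estimates the gaps in an arbitrary dense packing. These results are combined in Section \ref{sec:strain} to prove Theorem \ref{thm2}. The gaps of the random suspension are estimated in Section \ref{sec:random}. Theorems \ref{thm1} and \ref{thm3} are proved in Sections \ref{sec:main} and \ref{sec:SE}.

\section{Estimates in the narrow regions}\label{sec:neck}

From now on we dilate by $L:=1/r$. The particles $D_i=B_1(x_i)$ lie in $\Lambda:=LD$, and $\Omega$, $\E$, $\mathcal A$ refer to $\Lambda$. The fields $L\bu(\cdot/L)$ and $L\bU(\cdot/L)$ are again called $\bu$ and $\bU$. This does not change $\mu_{\rm eff}$, and $|\nabla^2\bU|\le C_0/L$. Since $\bU$ solves the Stokes equations in all of $\Lambda$,
\begin{equation}\label{orth}
\int_\Lambda e(\bU):e(\bv)=\E[\bU],\qquad \E[\bv]=\E[\bU]+\E[\bv-\bU],\qquad\bv\in\mathcal A[\bphi].
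\end{equation}
We regard $D_0:=\R^3\setminus\overline\Lambda$ as one more body. Put
$$\delta_{ij}:=\dist(D_i,D_j)\quad(i,j\ge0),\qquad n_{ij}:=\frac{x_i-x_j}{|x_i-x_j|}\quad(i,j\ge1).$$
For $i\ge1$, let $\delta_i\le\delta_i'$ be the two smallest of the numbers $\delta_{ij}$, $0\le j\le N$, $j\ne i$. Define
\begin{equation}\label{defW}
W_i:=1+\frac1{\delta_i'}+\ln_+\frac1{\delta_{i0}}.
\end{equation}

\subsection{Lower bound in one gap}
The following inequality goes back to Starovoitov \cite{St}. We prove the local form that we need.

\begin{lemma}\label{lem:squeeze}
Let $i,j\ge1$, $\delta_{ij}\le1/4$ and $B_4(x_i)\subset\Lambda$. If $\bv\in H^1(\Lambda;\R^3)$ is divergence-free and rigid on $D_i$ and $D_j$, then
$$\big|(\bv(x_i)-\bv(x_j))\cdot n_{ij}\big|^2\le C\delta_{ij}\int_{B_4(x_i)}|e(\bv)|^2.$$
\end{lemma}

\begin{proof}
Write $\delta=\delta_{ij}$, and choose coordinates $y=(y',y_3)$ in which $x_i=0$ and $x_j=(0',2+\delta)$. Subtracting a rigid displacement changes neither side, so assume that $\bv=0$ on $D_i$. Korn's inequality then gives $\|\nabla\bv\|_{L^2(B_4)}\le C\|e(\bv)\|_{L^2(B_4)}$.

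For $t<\sqrt\delta$, the total flux of $\bv$ out of the cylinder $\{|y'|<t,\ 0<y_3<2+\delta\}$ is zero. The top contributes $\pi t^2\bv^{(3)}(x_j)$. The part of the boundary in $D_i$ contributes nothing. Neither does the lateral band in $D_j$, since a rigid field has zero flux through such a band. Integration in $t$ gives
$$\frac\pi3\,\delta^{3/2}|\bv^{(3)}(x_j)|\le\int_G|\bv|,$$
where $G$ is the part of $\{|y'|<\sqrt\delta\}$ between the two balls. The height of $G$ is at most $3\delta$, so $|G|\le C\delta^2$. Poincar\'e's inequality on vertical segments gives $\|\bv\|_{L^2(G)}\le3\delta\|\nabla\bv\|_{L^2(G)}$. Hence $\int_G|\bv|\le C\delta^2\|\nabla\bv\|_{L^2(G)}$, and the lemma follows.
\end{proof}

\subsection{Auxiliary functions for the upper bound}
In this subsection $L$ is large, depending on $D$ and $\bphi$. In particular, $\Lambda$ has interior and exterior tangent balls of radius $2$ at every boundary point.

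\begin{prop}\label{prop:upper}
For every configuration,
$$\E[\bu]-\E[\bU]\le C\sum_{i=1}^N\big(|e(\bU)(x_i)|^2+C_0L^{-2}\big)W_i.$$
\end{prop}

Call $\{i,j\}\subset\{0,\dots,N\}$ a \emph{neck} if $\delta_{ij}<1/20$. Let $z_{ij}$ be the midpoint of a shortest segment from $D_i$ to $D_j$, and put $d_{ij}(x):=\dist(x,D_i)+\dist(x,D_j)\ge\delta_{ij}$.

\begin{lemma}\label{lem:neck}
The midpoints of distinct necks are at least $1/10$ apart. For every neck, $|x-z_{ij}|^2\le Cd_{ij}(x)$ on $\Omega_{ij}:=\{x\in\Omega:d_{ij}(x)<1\}$, and
\begin{equation}\label{neckint}
\int_{\Omega_{ij}}d_{ij}^{-3}\le\frac C{\delta_{ij}},\qquad\int_{\Omega_{ij}}d_{ij}^{-2}\le C|\ln\delta_{ij}|.
\end{equation}
\end{lemma}

\begin{proof}
If two midpoints were closer than $1/10$, a ball of radius $1/7$ would meet three bodies. We may replace $D_0$ by an exterior tangent unit ball. This gives three points at mutual distances at least $2$ in a ball of radius $8/7<2/\sqrt3$, which is impossible.

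Let $x\in\Omega$ and $d_{ij}(x)\le t\le1$. If $i,j\ge1$, then
$$2|x-z_{ij}|^2+2\le|x-x_i|^2+|x-x_j|^2\le2(1+t)^2,$$
so $|x-z_{ij}|^2\le3t$. If $j=0$, let $n$ be the unit vector from $x_i$ towards $z_{i0}$, and put $y=x-x_i$. The ball of radius $2$ about $x_i-(1-\delta_{i0})n$ lies in $\Lambda$, and $\delta_{i0}\le t$. Hence $|y+n|\ge2-2t$, and
$$|y-n|^2=2|y|^2+2-|y+n|^2\le12t.$$
In both cases $|x-z_{ij}|\le C\sqrt t$. Since also $1<|x-x_i|\le1+t$, the set of such $x$ has measure at most $Ct^2$. Summation over dyadic values of $t$ gives \eqref{neckint}.
\end{proof}

We \emph{pair} two particles $i,j\ge1$ if they form a neck and $\delta_{ij}<\min(\delta_i',\delta_j')$. We \emph{attach} $i$ to the wall if $\{i,0\}$ is a neck and $\delta_{i0}<\delta_i'$. In either case the partner of $i$ is its unique nearest body. So the particles split into \emph{groups}: pairs, attached particles, and free single particles. Gluing close particles is in the spirit of the short circuits of \cite{GG} and the clusters of \cite{DG}, but a group here has at most two members. By \eqref{defW}, with $W_0:=0$,
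\begin{equation}\label{second}
\delta_{ij}^{-1}\le W_i+W_j\quad\text{for every neck that is neither a pair nor an attachment.}
\end{equation}
We identify a group $K$ with the union of its closed balls. Put $z_K=z_{i0}$ if $K$ is an attached particle $i$, and otherwise let $z_K$ be the center of a ball of $K$. Set $W(K):=\sum_{|x_j-z_K|<5}W_j$.

\begin{lemma}\label{lem:aux}
Let ${\bf V}\in C^2(\overline{B_5(z_K)};\R^3)$ be divergence-free, with ${\bf V}(z_K)=0$ if $K$ is attached. Then there is a divergence-free $\bw_K\in H^1_0(\Lambda\cap B_5(z_K);\R^3)$ that equals ${\bf V}$ on $K$, vanishes on the other particles, and satisfies
$$\int|\nabla\bw_K|^2\le C\|{\bf V}\|_{C^2}^2\,W(K).$$
\end{lemma}

\begin{proof}
Assume that $\|{\bf V}\|_{C^2}=1$.

{\bf Step 1. The vector potential.} The field
$${\bf A}(x)=\int_0^1t\,{\bf V}\big(z_K+t(x-z_K)\big)\times(x-z_K)\,dt$$
satisfies $\nabla\times{\bf A}={\bf V}$ and $\|{\bf A}\|_{C^2}\le C$. If $K$ is attached, then $|{\bf A}(x)|\le C|x-z_K|^2$. Call a neck \emph{ordinary} if it joins a ball of $K$ to a body outside $K$ and is not an attachment. For the midpoint $z$ of each ordinary neck, subtract from ${\bf A}$ the gradient of $\chi(x-z)\,{\bf A}(z)\cdot(x-z)$, where $\chi\in C_c^\infty(B_{1/20})$ is fixed and $\chi(0)=1$. By Lemma \ref{lem:neck}, the stated properties persist, and now ${\bf A}$ vanishes at all these midpoints.

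{\bf Step 2. The cutoff.} Let $F$ be the union of $\{\dist(\cdot,K)\ge1\}$ and the closures of all bodies outside $K$, including $D_0$. Put $d=\dist(\cdot,K)+\dist(\cdot,F)$. Let $\varrho_K,\varrho_F$ be the regularized distances to $K$ and $F$ \cite[Chapter VI]{Ste}. They are comparable to the true distances, and their derivatives of order $k\le2$ are bounded by $C\dist^{1-k}$. Set $\zeta=\eta(\varrho_K/\varrho_F)$, where $\eta$ is smooth, $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty]$. Then $\zeta=1$ near $K$, $\zeta=0$ near $F$, and $|\nabla^k\zeta|\le Cd^{-k}$ for $k=1,2$. The field
$$\bw_K:=\nabla\times(\zeta{\bf A})$$
has the required values and support.

{\bf Step 3. The energy.} We have $|\nabla\bw_K|\le C$, except at points of $\Omega$ where $d<1/20$. At such a point $d=d_{ij}$ for a neck joining $K$ to another body, and $|\nabla\bw_K|\le C(|{\bf A}|d^{-2}+d^{-1})$. By Step 1 and Lemma \ref{lem:neck}, $|{\bf A}|\le Cd^{1/2}$ if the neck is ordinary, and $|{\bf A}|\le Cd$ if it is an attachment. So $|\nabla\bw_K|^2$ is at most $Cd_{ij}^{-3}$ in the first case and $Cd_{ij}^{-2}$ in the second. Now use \eqref{neckint}, \eqref{second} and \eqref{defW}.
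\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Before dilating, extend $\bU$ to a smooth divergence-free field near $\overline D$. To do so, take any smooth extension and correct its divergence outside $D$ by integrating along the normals. For each group $K$, let $\bpsi_K\in\Psi$ have the same value and curl as $\bU$ at $z_K$. Then ${\bf V}=\bpsi_K-\bU$ vanishes at $z_K$, and
$$\|{\bf V}\|_{C^2(B_5(z_K))}\le C|e(\bU)(x_j)|+C_0/L\quad\text{whenever }|x_j-z_K|<5.$$
With $\bw_K$ from Lemma \ref{lem:aux}, the field $\bU+\sum_K\bw_K$ belongs to $\mathcal A[\bphi]$. The balls $B_5(z_K)$ have bounded overlap. The result follows from \eqref{orth} and the minimality of $\bu$.
\end{proof}

\section{Estimates of the gaps in a dense packing}\label{sec:packing}

A \emph{packing} is a set $X\subset\R^3$ with mutual distances at least $2$. It is \emph{saturated} if every point of $\R^3$ is at distance less than $2$ from $X$. The number density corresponding to $\lambda_*$ is $\rho_*:=1/\sqrt{32}$.

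A \emph{pattern} is an orthogonal image of the set of twelve neighbors of the origin in the face-centered cubic or the hexagonal close packing. It consists of a regular hexagon centered at $0$ and a triangle on each side of the plane of the hexagon. We use two elementary facts.

\begin{itemize}
\item[(P1)] The convex hull of a pattern has eight triangular and six square faces, with edges of length $2$, and it contains $\overline{B_{\sqrt2}(0)}$. Two points of a pattern at distance $2\sqrt2$ are opposite vertices of a square face.
\item[(P2)] For every $a\ne0$, a pattern has three linearly independent points $w$ with $w\cdot a<0$.
\end{itemize}

For (P2), take one of the two triangles if $a$ is normal to the hexagon. Otherwise two independent vertices of the hexagon qualify. So does one of the other six points, since these sum to zero and span $\R^3$. By (P1), for every $z$ there is a point $w$ of the pattern with
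\begin{equation}\label{descent}
|z-w|^2\le|z|^2+4-2\sqrt2\,|z|.
\end{equation}

A \emph{cage} consists of $0$, a pattern, and the six mirror images of $0$ in the square faces. These $19$ points are the vertices of eight regular tetrahedra and six regular octahedra, the \emph{cells} of the cage. The cells have $60$ edges in all, and any two cells are joined by a chain of cells sharing triangular faces.

Fix a small absolute constant $\tau>0$; it is subject to finitely many smallness conditions below. A point $x\in X$ is \emph{regular} if, for some cage $S$, each point of $x+S$ is within $\tau$ of a point of $X$. These $19$ points of $X$, with the induced edges and cells, form a \emph{$\tau$-cage} of $x$. For regular $x$, put
$$g(x):=\sum_{\text{edges }\{y,z\}}\big(|y-z|-2\big)\le120\tau<1,$$
where we choose a $\tau$-cage for which the sum is smallest. For the other points of $X$ put $g(x):=1$. Define a weight on $\R^3$ by
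$$f(y):=\begin{cases}\max\{g(x):x\in X\cap B_7(y)\},&\dist(y,X)<2,\\1,&\text{otherwise.}\end{cases}$$
For a bounded measurable set $A$, let
$$\partial_*A:=\{\dist(\cdot,\partial A)<30\},\qquad\df(A):=\rho_*|A|-\#(X\cap A)+|\partial_*A|.$$

\begin{prop}\label{prop:kepler}
For every packing $X$ and every bounded measurable set $A$,
$$|\partial_*A|+\sum_{x\in X\cap A}g(x)+\int_Af\le C\df(A).$$
\end{prop}

We use the following theorem from \cite[Section 1]{Ha}; it is also stated in \cite[Section 2]{Ha2}. The function $\mathcal V$ below is an affine function of Hales's score.

\begin{theorem}[Hales]\label{hales}
There are a compact space $\mathcal D$, the space of decomposition stars, and a continuous function $\mathcal V:\mathcal D\to\R$ with the following properties. Each point $y$ of a saturated packing $Y$ determines an element $\mathcal D(y,Y)\in\mathcal D$, whose coordinates include the positions, relative to $y$, of the nearby points of $Y$. If ${\rm Vor}(y)$ is the Voronoi cell of $y$, then
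$$\sum_{y\in Y\cap B_R}\big(\mathcal V(\mathcal D(y,Y))-|{\rm Vor}(y)|\big)\le C_YR^2,\qquad R\ge1.$$
The minimum of $\mathcal V$ is $\sqrt{32}$. At every minimizer, the points at nonzero distance at most $2.51$ from the center form a pattern.
\end{theorem}

In the next two lemmas $Y$ is a periodic saturated packing, with $n$ points in a period cell of volume $V$. Counts and sums are taken over one period.

\begin{lemma}\label{lem:irregular}
The number of points of $Y$ that are not regular is at most $C(\rho_*V-n)$. In particular, $\rho_*V\ge n$.
\end{lemma}

\begin{proof}
Call $y$ \emph{good} if, for some pattern $S$, each point of $y+S$ is within $\tau'$ of $Y$. By compactness of $\mathcal D$, there is $c(\tau')>0$ such that $\mathcal V(\mathcal D(y,Y))\ge\sqrt{32}+c(\tau')$ when $y$ is not good. Sum over $Y\cap B_R$ and let $R\to\infty$. Theorem \ref{hales} gives
$$c(\tau')\,\#\{y\text{ not good}\}\le V-\sqrt{32}\,n.$$

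It remains to show that, for $\tau'$ small in terms of $\tau$, a point $y$ is regular if all points of $Y\cap B_3(y)$ are good. Passing to a local limit of packings, it suffices to treat $\tau'=0$ and $y=0$. Then \eqref{descent} shows that every point of the packing at distance $2$ from a good point belongs to its pattern. Let $w_1w_2w_3w_4$ be a square face of the pattern of $0$. The points $w_2,w_4$ belong to the pattern about $w_1$, so by (P1) they are opposite vertices of one of its square faces. The other two vertices are the two points at distance $2$ from each of $w_1,w_2,w_4$. These are $0$ and its mirror image in $w_1w_2w_3w_4$. Thus the packing contains the whole cage.
\end{proof}

\begin{lemma}\label{lem:linear}
We have $\sum_{y\in Y}g(y)\le C(\rho_*V-n)$.
\end{lemma}

\begin{proof}
{\bf Step 1. Distinct cells do not overlap.} Let $T$ be the vertex set of a cell of a $\tau$-cage. It is $\tau$-close to a regular polyhedron with center $o$ and circumradius $R\in\{\sqrt{3/2},\sqrt2\}$. Every point of $B_{3/2}(o)$ is at distance less than $2$ from $T$. Hence $Y\cap B_{3/2}(o)=T$.

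The convex hull of $T$ is the union of the three-dimensional Delaunay polytopes of the finite set $T$. We claim that the circumscribed sphere of each of them is $C\tau$-close to $\partial B_R(o)$. This is clear for a tetrahedron. For an octahedron, take $o=0$ and let $z$ be the center of the sphere. At least four of the six numbers $z\cdot y-|y|^2/2$, $y\in T$, equal their maximum. Two of these four come from opposite vertices, so the maximum is at most $-1+C\tau(1+|z|)$. It is also at least $\sqrt{2/3}\,|z|-1-C\tau(1+|z|)$. Hence $|z|\le C\tau$, which proves the claim.

These spheres lie in $B_{3/2}(o)$, so the polytopes are Delaunay polytopes of $Y$. If the hulls of two cells have a common interior point, they therefore share a Delaunay polytope. Their centers $o,o'$ then satisfy $|o-o'|\le C\tau$, and $Y\cap B_{3/2}(o)=T$ shows that the cells coincide.

{\bf Step 2. The volume of a cell.} The regular tetrahedron and octahedron are infinitesimally rigid \cite{De}, and with $k$ vertices they have $3k-6$ edges. So the edge lengths are local coordinates modulo rigid motions, and the volume is a smooth function of them. At the regular shape its partial derivatives are equal by symmetry, and positive by homogeneity. A cell with edge lengths $2+\varepsilon_l$, $0\le\varepsilon_l\le2\tau$, thus has volume at least
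$$\frac{2\sqrt2}3+c\sum_l\varepsilon_l\quad\text{(tetrahedron)},\qquad\frac{8\sqrt2}3+c\sum_l\varepsilon_l\quad\text{(octahedron)}.$$
Give to each regular point one quarter of the volume of each tetrahedron of its $\tau$-cage, and one sixth of the volume of each octahedron. By Step 1 no volume is given twice. Since $\frac84\cdot\frac{2\sqrt2}3+\frac66\cdot\frac{8\sqrt2}3=\sqrt{32}$, we get
$$V\ge\sum_{y\text{ regular}}\big(\sqrt{32}+c\,g(y)\big).$$
Together with Lemma \ref{lem:irregular}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kepler}]
Take a large cubic period cell of the face-centered cubic packing, of volume $V$, that contains $A+B_{40}$. Delete the lattice points at distance less than $2$ from $A$, insert $X\cap A$, and repeat periodically. Then add $m\ge0$ points per period to obtain a saturated packing $Y$, with $n$ points per period. The lattice Voronoi cells of the deleted points lie in $A\cup\partial_*A$. Hence
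$$0\le\rho_*V-n\le\df(A)-m-(1-\rho_*)|\partial_*A|.$$
So $m$, $|\partial_*A|$ and $\rho_*V-n$ are all at most $C\df(A)$.

If $x\in X\cap A$ is at distance at least $3$ from $\partial A$ and from the added points, then any $\tau$-cage of $x$ in $Y$ lies in $X$. Thus $g(x)$ is at most its value computed in $Y$. The remaining points of $X\cap A$ number at most $C(m+|\partial_*A|)$. Lemma \ref{lem:linear} now bounds $\sum_{X\cap A}g$.

Finally, a point of $A$ at distance at least $2$ from $X$ is within distance $2$ of an added point. Therefore $\int_Af\le|\partial_*A|+Cm+C\sum_{X\cap A}g$.
\end{proof}

\section{Estimates of the averaged strain and proof of Theorem \ref{thm2}}\label{sec:strain}

We apply Section \ref{sec:packing} to $X=\{x_1,\dots,x_N\}$, and redefine $f$ to be $1$ on $\partial_*\Lambda$. Then $0<f\le1$, and Proposition \ref{prop:kepler} gives
\begin{equation}\label{intf}
\int_\Lambda f\le C\df(\Lambda)\le C(\lambda_*-\lambda+C_Dr)|\Lambda|.
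\end{equation}
The next proposition says that, after averaging over a few particle diameters, the suspension has local viscosity at least $c\mu/f$.

\begin{prop}\label{prop:strain}
Let $\bv\in H^1(\Lambda;\R^3)$ be divergence-free and rigid on each particle. Then there is $\bar\bv\in H^1(\Lambda;\R^3)$, equal to $\bv$ near $\partial\Lambda$, such that
\begin{equation}\label{strain1}
\int_\Lambda\Big(|\bar\bv-\bv|^2+\frac{|e(\bar\bv)|^2}f\Big)\le C\E[\bv],
\end{equation}
and, for $k=1,\dots,N$,
\begin{equation}\label{strain2}
\Big|\bv(x_k)-\frac1{|D_k|}\int_{D_k}\bar\bv\Big|^2\le C\E[\bv]\int_{D_k}f.
\end{equation}
\end{prop}

\begin{proof}
Let $I$ be the set of indices $i$ such that $x_i$ is regular and $\dist(x_i,\partial\Lambda)>20$. For $i\in I$, let $S_i$ be the chosen $\tau$-cage of $x_i$, and put $\E_i:=\int_{B_7(x_i)}|e(\bv)|^2$.

{\bf Step 1. A rigid motion for each cage.} A cage is infinitesimally rigid, because its cells are, and they are linked by common triangles. Thus the linear map from vertex velocities to rates of change of edge lengths has rank $3\cdot19-6$. For small $\tau$, the corresponding map of a $\tau$-cage has the same rank, and its nonzero singular values are bounded below. Apply Lemma \ref{lem:squeeze} to each edge of $S_i$. We obtain $\bpsi_i\in\Psi$ with
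\begin{equation}\label{fit}
\sum_{x\in S_i}|\bv(x)-\bpsi_i(x)|^2\le Cg(x_i)\E_i.
\end{equation}
By Korn's inequality, some $\bpsi\in\Psi$ satisfies $\int_{B_7(x_i)}|\bv-\bpsi|^2\le C\E_i$. The value of $\bv-\bpsi$ at a center is its mean over the particle. So \eqref{fit} gives $|\bpsi-\bpsi_i|^2\le C\E_i$ on $S_i$, and therefore
\begin{equation}\label{korn}
\int_{B_7(x_i)}|\bv-\bpsi_i|^2\le C\E_i.
\end{equation}

{\bf Step 2. Comparison of nearby cages.} Let $i\in I$, and let $x_k$ be another center with $t=|x_k-x_i|\le5$. By \eqref{descent}, one of the twelve neighbors $x_j$ of $x_i$ in $S_i$ satisfies
\begin{equation}\label{descent2}
|x_k-x_j|^2\le t^2+4-2\sqrt2\,t+C\tau\le t^2-1.
\end{equation}
If $t\le5/2$, the middle expression is less than $4$, so $x_k=x_j$.

Suppose that $j\in I$ and that $x_j$ is one of the twelve neighbors of $x_i$. Take a triangular face $x_ix_jx_l$ of a cell of $S_i$. By the last observation, its vertices belong to $S_j$ as well. A rigid displacement is controlled by its values on a nearly equilateral triangle. Hence \eqref{fit} gives
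\begin{equation}\label{adjacent}
|\bpsi_i-\bpsi_j|^2\le C\big(g(x_i)\E_i+g(x_j)\E_j\big)\quad\text{on }B_7(x_i).
\end{equation}

Now let $y\in\Lambda$ with $f(y)<1$. There is a center $x_k$ with $|x_k-y|<2$, and all centers in $B_7(y)$ have their indices in $I$. If $|x_i-y|<3$, repeated use of \eqref{descent2} leads from $x_i$ to $x_k$ in at most $25$ steps, all within $B_5(x_k)\subset B_7(y)$. Summing \eqref{adjacent} along the path, we find
\begin{equation}\label{chain}
|\bpsi_i(y)-\bpsi_k(y)|^2\le Cf(y)\int_{B_{14}(y)}|e(\bv)|^2.
\end{equation}

{\bf Step 3. Gluing.} Fix $\eta\in C_c^\infty(B_3)$ with $\eta\ge0$ and $\eta=1$ on $B_2$. Put
$$\chi_i:=\frac{\eta(\cdot-x_i)}{\max\{1,\sum_{j\in I}\eta(\cdot-x_j)\}},\qquad\bar\bv:=\bv+\sum_{i\in I}\chi_i(\bpsi_i-\bv).$$
By \eqref{korn} and bounded overlap,
\begin{equation}\label{crude}
\int_\Lambda\big(|\bar\bv-\bv|^2+|e(\bar\bv)|^2\big)\le C\E[\bv].
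\end{equation}
If $f(y)<1$ and $|x_k-y|<2$, then $\sum\chi_i=1$ near $y$. There $\bar\bv-\bpsi_k=\sum\chi_i(\bpsi_i-\bpsi_k)$. By \eqref{chain}, for almost every such $y$,
\begin{equation}\label{fine}
|e(\bar\bv)(y)|^2+|\bar\bv(y)-\bpsi_k(y)|^2\le Cf(y)\int_{B_{14}(y)}|e(\bv)|^2.
\end{equation}
Using \eqref{crude} on $\{f=1\}$ and \eqref{fine} on $\{f<1\}$, we obtain \eqref{strain1}.

If $k\notin I$, then $f=1$ on $D_k$, and \eqref{strain2} follows from \eqref{crude}. If $k\in I$, then \eqref{korn}, \eqref{crude} and \eqref{fine} give $\int_{D_k}|\bar\bv-\bpsi_k|^2/f\le C\E[\bv]$. Moreover $f\ge g(x_k)$ on $D_k$. So \eqref{strain2} follows from the Cauchy--Schwarz inequality and \eqref{fit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By \eqref{strain1} and \eqref{intf},
$$\Big(\int_\Lambda|e(\bar\bu)|\Big)^2\le\int_\Lambda f\int_\Lambda\frac{|e(\bar\bu)|^2}f\le C(\lambda_*-\lambda+C_Dr)\,|\Lambda|\,\E[\bu].$$
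Since $\bar\bu=\bu$ on $\partial\Lambda$, undoing the dilation gives \eqref{univ}. The bound for the stress follows from \eqref{power}, whose left side is unchanged when a constant is added to $p$.
\end{proof}

\section{Estimates of the gaps in the random suspension}\label{sec:random}

This section proves the following proposition.

\begin{prop}\label{prop:random}
Let $0<\lambda<\lambda_*$, and let $h\in C(\overline D)$ be nonnegative and not identically zero. Put $H:=L^3\int_Dh$. Then, with high probability,
\begin{align}
\sum_{i=1}^Nh(x_i/L)&\ge c\lambda H,\label{ra}\\
\int_\Lambda h(y/L)f(y)\,dy&\le C(\lambda_*-\lambda)H,\label{rb}\\
\sum_{i=1}^Nh(x_i/L)\,W_i&\le\frac{C\lambda}{\lambda_*-\lambda}\,H.\label{rc}
\end{align}
\end{prop}

For $A\subset\R^3$, let $Z_n(A)$ be the measure of the set of points in $A^n$ with mutual distances greater than $2$. Put
$$\Xi(A,\beta):=\sum_{n\ge0}\frac{e^{\beta n}}{n!}Z_n(A).$$
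The centers range over $\Lambda':=\{x\in\Lambda:\dist(x,\partial\Lambda)>1\}$. Throughout, $Q$ is a cube with $\overline Q\subset D$, $Q_L:=LQ$, and $N_Q$ is the number of centers in $Q_L$.

We use the existence of the thermodynamic limit \cite[Section 3.4]{Ru}. There is a convex increasing function $P$ such that
\begin{equation}\label{thermo1}
|A|^{-1}\ln\Xi(A,\beta)\to P(\beta)
\end{equation}
along cubes of growing side, and along $\Lambda'$ and $\Lambda'\setminus Q_L$ as $L\to\infty$. If $n/|\Lambda|\to\rho\in(0,\rho_*)$, then
\begin{equation}\label{thermo2}
|\Lambda|^{-1}\ln\big(Z_n(\Lambda')/n!\big)\to\inf_\beta\big(P(\beta)-\beta\rho\big).
\end{equation}
The pressure is $\Pi(\lambda)=P(\beta)$, where $\rho=3\lambda/(4\pi)$ belongs to the subdifferential $\partial P(\beta)$.

\subsection{Estimates of the pressure}

\begin{lemma}\label{lem:pressure}
For large $\beta$, we have $|P(\beta)-\rho_*(\beta-3\ln\beta)|\le C$. Every $\rho\in(0,\rho_*)$ belongs to some $\partial P(\beta)$. For all $\beta$ and all $\rho,\rho'\in\partial P(\beta)$,
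\begin{equation}\label{compare}
\rho'\asymp\rho,\qquad\rho_*-\rho'\asymp\rho_*-\rho,\qquad P(\beta)\asymp\frac\rho{\rho_*-\rho}.
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1. Lower bound of $P$.} Take a face-centered cubic lattice with minimal distance $2+2/\beta$, and let one center move in the ball of radius $1/\beta$ about each site. For large $\beta$ this gives
$$P(\beta)\ge\rho_*(1+1/\beta)^{-3}(\beta-3\ln\beta)\ge\rho_*(\beta-3\ln\beta)-C.$$

{\bf Step 2. Upper bound of $P$.} Let $A$ be a cube of integer side, and put $n_*=\rho_*|A|+|\partial_*A|$. For a packing of $n$ points in $A$, Proposition \ref{prop:kepler} gives $n_*-n\ge2c\sum_ig(x_i)$. If $e^{-\beta/2}\le\beta^{-3}$, it follows that
\begin{equation}\label{weight}
e^{\beta n}\le e^{\beta n_*}\beta^{-3(n_*-n)}\prod_ie^{-c\beta g(x_i)}.
\end{equation}
We claim that, integrating over all such packings,
\begin{equation}\label{entropy}
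\frac1{n!}\int\prod_ie^{-c\beta g(x_i)}\,dx_1\cdots dx_n\le\binom{|A|}n(C\beta^{-3})^n.
\end{equation}

Divide $A$ into unit cubes. Each contains at most one point. Fix the $n$ occupied cubes, and label the points by their cubes. By (P2) and compactness of the set of patterns, for small $\tau$ every regular point has three \emph{parents} among its twelve neighbors: their first coordinates are smaller than its own, and the unit vectors towards them have determinant at least $c$ in absolute value. For each point, record either that it is not regular, or the labels of its parents. There are at most $C^n$ records. In any record that occurs, the parent relation has no cycles.

For a fixed record, a point that is not regular contributes the factor $e^{-c\beta}\le C\beta^{-3}$. For a regular point $x$ with parents $y_1,y_2,y_3$, put $t_l=|x-y_l|-2$. Its factor is at most $e^{-c\beta(t_1+t_2+t_3)}$, times the indicator that $t_l\ge0$ and that the determinant condition holds. On this set the map $x\mapsto(t_1,t_2,t_3)$ is at most two-to-one and has Jacobian at least $c$. So the integral of the factor in $x$ is at most $C\beta^{-3}$, wherever the parents are. Integrating each point before its parents proves \eqref{entropy}.

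By \eqref{weight} and \eqref{entropy}, $\Xi(A,\beta)\le(e^\beta\beta^{-3})^{n_*}(1+C)^{|A|}$. Hence $P(\beta)\le\rho_*(\beta-3\ln\beta)+C$.

{\bf Step 3. The density.} Let $\beta\ge\beta_0$, a large absolute constant, and let $\rho\in\partial P(\beta)$. For $t\ge1/2$, convexity gives $P(t\beta)-P(\beta)\ge\rho(t-1)\beta$. By Steps 1 and 2,
$$(\rho_*-\rho)(t-1)\beta\ge3\rho_*\ln t-C.$$
Taking $t=1/2$, and then $t$ a large absolute constant, we get $\rho_*-\rho\asymp1/\beta$. For large $\beta_0$ we also have $\rho\asymp1$ and $P(\beta)\asymp\beta$.

For $\beta\le\beta_0$, monotonicity of $\partial P$ gives $\rho_*-\rho\asymp1$. The derivative $\partial_\beta\ln\Xi(A,\beta)$ is the mean number of points. It also equals $e^\beta$ times the mean volume available in $A$ for one more point. Each point excludes a volume at most $|B_2|$, so
$$\frac{e^\beta}{1+|B_2|e^\beta}\le\frac{\partial_\beta\ln\Xi(A,\beta)}{|A|}\le e^\beta.$$
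Integrate in $\beta$ and pass to the limit. This yields $\rho\asymp e^\beta\asymp P(\beta)$ for $\beta\le\beta_0$. All assertions follow.
\end{proof}

From now on $\rho=3\lambda/(4\pi)=N/|\Lambda|$, and $\beta$ is fixed with $\rho\in\partial P(\beta)$. We write $Z_n=Z_n(\Lambda')$ and $\Pi=P(\beta)$. By \eqref{thermo2},
\begin{equation}\label{ZN}
Z_N/N!=\exp\big(\Pi|\Lambda|-\beta N+o(N)\big),
\end{equation}
and the same holds with $N-3$ in place of $N$.

\subsection{Estimates of the local density and of close pairs}

\begin{lemma}\label{lem:density}
With high probability, $N_Q\asymp\lambda|Q_L|$ and $\df(Q_L)\le C(\lambda_*-\lambda)|Q_L|$.
\end{lemma}

\begin{proof}
Drop the constraints between the points inside and outside $Q_L$. By \eqref{thermo1} and \eqref{ZN}, for fixed $t\in\R$,
$$\mathbb E\,e^{tN_Q}\le\frac{\Xi(Q_L,\beta+t)\,\Xi(\Lambda'\setminus Q_L,\beta)}{e^{\beta N}Z_N/N!}=\exp\big((P(\beta+t)-P(\beta))|Q_L|+o(N)\big).$$
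Apply Markov's inequality with small $t$ of either sign. It shows that the distance from $N_Q/|Q_L|$ to $\partial P(\beta)$ tends to zero in probability. Now use \eqref{compare} and $|\partial_*Q_L|=O(L^2)$.
\end{proof}

For $0<s<1/10$, define
$$T_s:=\sum_{x_i\in Q_L,\ \delta_i\le2s}\frac1{\delta_i'}.$$
The next lemma has no useful dependence on $\lambda$. It serves only to discard the smallest gaps and thin layers.

\begin{lemma}\label{lem:corr}
For large $N$ and every measurable $A\subset\Lambda$,
$$\mathbb E\sum_{x_i\in A}W_i\le C_0(|A|+L^2),\qquad\mathbb E\,T_s\le C_0\,s|\ln s|\,|Q_L|.$$
\end{lemma}

\begin{proof}
The ratio $a_n=Z_{n+1}/Z_n$ is the mean of the volume $v$ available for one more point, given $n$ points. Since $Z_{n+2}/Z_n$ is at least the mean of $v(v-|B_2|)$, we have Ginibre's inequality \cite{Gi}:
$$a_{n+1}\ge a_n-|B_2|.$$
Choose $0<\epsilon<1/3$ with $\theta:=2(1+|B_2|)\epsilon<e^{-\beta}$. Put $m=N-3$ and $k=\lfloor\epsilon N\rfloor$. If $a_m<\epsilon N$, then $a_n/(n+1)\le\theta$ for $m-k\le n<m$. On the other hand, $Z_{m-k}/(m-k)!\le e^{-\beta(m-k)}\Xi(\Lambda',\beta)$. By \eqref{thermo1} and \eqref{ZN},
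$$e^{-\beta k+o(N)}\le\frac{Z_m/m!}{Z_{m-k}/(m-k)!}\le\theta^k,$$
which is false for large $N$. So $a_{N-3}\ge\epsilon N$, and hence $a_{N-2},a_{N-1}\ge\epsilon N/2$. The correlation function of order $l\le3$ of the centers is therefore at most $N^lZ_{N-l}/Z_N\le C_0$.

Now use
$$\frac1{\delta_i'}\le1+\sum_{j<k}\frac{2\cdot{\bf 1}\{\delta_{ij}<1,\ \delta_{ik}<1\}}{\delta_{ij}+\delta_{ik}}.$$
For fixed $x_i$, the terms with $j,k\ge1$ integrate to at most $C_0\int_0^1\int_0^1(a+b)^{-1}\,da\,db\le C_0$. The terms with $j=0$ give at most $C_0(1+|\ln\delta_{i0}|){\bf 1}\{\delta_{i0}<1\}$. The integral of this function over $x_i\in\Lambda'$ is at most $C_0L^2$, which also covers the last term of \eqref{defW}. For $T_s$ the wall plays no role, and one of the two gaps is restricted to $(0,2s]$. This gives the factor $\int_0^{2s}(1+|\ln a|)\,da\le Cs|\ln s|$.
\end{proof}

Call $\{i,j\}$ an \emph{isolated pair} if $x_i,x_j\in Q_L$, $\delta_{ij}<s$, and $\delta_i',\delta_j'>2s$. Isolated pairs are disjoint. Let $G_s$ be their number.

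\begin{lemma}\label{lem:pairs}
For fixed $s\in(0,1/10)$, with high probability, $G_s\le Cs\Pi|Q_L|$.
\end{lemma}

\begin{proof}
For a set $S$ of disjoint pairs of indices, let $\mathcal C_S$ be the set of configurations in which every pair of $S$ is isolated. Define a map $\Phi_S$ on $\mathcal C_S$ as follows. For each pair of $S$, keep its midpoint and direction, and change its separation from $2+\delta_{ij}$ to $2-\delta_{ij}$. The map is injective, and its Jacobian is
$$\prod_{\{i,j\}\in S}\Big(\frac{2-\delta_{ij}}{2+\delta_{ij}}\Big)^2\ge2^{-\#S}.$$
Each center moves by less than $s$, and the moved centers remain in $Q_L$. So in the image exactly the pairs of $S$ overlap. Hence the sets $\Phi_S(\mathcal C_S)$ are disjoint, and
$$Z_N\,\mathbb E\,(3/2)^{G_s}=\sum_S2^{-\#S}|\mathcal C_S|\le\Big|\bigcup_S\Phi_S(\mathcal C_S)\Big|.$$
In every image, the points in $Q_L$ have mutual distances greater than $2-s$, and the points outside $Q_L$ have mutual distances greater than $2$. Dilate the former by $\gamma=2/(2-s)$. By \eqref{thermo1} and \eqref{ZN},
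$$\mathbb E\,(3/2)^{G_s}\le\frac{\Xi(\gamma Q_L,\beta)\,\Xi(\Lambda'\setminus Q_L,\beta)}{e^{\beta N}Z_N/N!}=\exp\big((\gamma^3-1)\Pi|Q_L|+o(N)\big).$$
Since $\gamma^3-1\le2s$, Markov's inequality completes the proof.
\end{proof}

\subsection{Estimates of the second smallest gap}

\begin{lemma}\label{lem:hardy}
With high probability, $\sum_{x_i\in Q_L}W_i\le C\Pi|Q_L|$.
\end{lemma}

\begin{proof}
Fix $s\in(0,1/10)$. For large $L$, the particles centered in $Q_L$ are far from the wall.

{\bf Step 1. A bounded vector field with large divergence.} Let $0\le\kappa\le1$ be a fixed smooth function, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Put $m_i=\min(1,\delta_i/s)$ and
$$\boldsymbol\xi_i:=\sum_{\substack{1\le j<k\\ j,k\ne i}}\kappa(\delta_{ij}+\delta_{ik})\,\frac{\delta_{ij}-\delta_{ik}}{\delta_{ij}+\delta_{ik}}\,(n_{ij}-n_{ik}).$$
Only a bounded number of terms are nonzero, so $|\boldsymbol\xi_i|\le C$. We have $\nabla_{x_i}\delta_{ij}=n_{ij}$ and $(n_{ij}+n_{ik})\cdot(n_{ij}-n_{ik})=0$. Therefore
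\begin{equation}\label{div}
\nabla_{x_i}\cdot\boldsymbol\xi_i=\sum_{j<k}\kappa(\delta_{ij}+\delta_{ik})\,\frac{|n_{ij}-n_{ik}|^2}{\delta_{ij}+\delta_{ik}}+O(1).
\end{equation}
Moreover $2\le|x_j-x_k|\le2|n_{ij}-n_{ik}|+\delta_{ij}+\delta_{ik}$. So $|n_{ij}-n_{ik}|\ge1/2$ in every nonzero term. If $\delta_i'\le1/4$, keep only the term of the two nearest neighbors in \eqref{div}. In all cases we obtain
\begin{equation}\label{div2}
\nabla_{x_i}\cdot(m_i\boldsymbol\xi_i)\ge\frac{m_i}{8\delta_i'}-C-\frac Cs\,{\bf 1}\{\delta_i<s\},\qquad|\nabla_{x_i}(m_i\boldsymbol\xi_i)|\le\frac Cs.
\end{equation}

{\bf Step 2. Integration by parts.} Let $Q^-$ be the set of points of $Q_L$ at distance more than $6$ from $\partial Q_L$. Take a nonnegative partition of unity $(\omega_z)_{z\in\mathbb Z^3}$ formed by the translates of one function in $C_c^\infty(B_1)$. Keep only those $z$ for which $B_1(z)$ meets $Q^-$, and set
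$$F_z:=\sum_i\nabla_{x_i}\cdot\big(\omega_z(x_i)\,m_i\boldsymbol\xi_i\big),\qquad F:=\sum_zF_z.$$
Then $|F_z|\le C/s$, and $F_z$ depends only on the centers in $B_5(z)$.

Fix all centers except $x_i$. The function $x_i\mapsto\omega_z(x_i)m_i\boldsymbol\xi_i$, extended by zero to the forbidden positions, is Lipschitz and has compact support. So its divergence has integral zero. If $|z-z'|>10$, then $F_{z'}$ does not change as $x_i$ varies in $B_1(z)$. As the law of the configuration is uniform, $\mathbb E\,F_zF_{z'}=0$. It follows that
\begin{equation}\label{variance}
\mathbb E\,F^2\le Cs^{-2}|Q_L|.
\end{equation}

{\bf Step 3. Conclusion.} Suppose that $x_i$ lies in the support of one of the functions $\omega_z$ we kept, and that $\delta_i=\delta_{ij}<s$. Then $x_i,x_j\in Q_L$. Either $\{i,j\}$ is isolated, or $\min(\delta_i',\delta_j')\le2s$. Each particle has a bounded number of close neighbors, and at most $2sT_s$ centers $x_l\in Q_L$ have $\delta_l'\le2s$. So the number of such $i$ is at most $2G_s+CsT_s$. Also $\sum_{x_i\in Q_L}(1-m_i)/\delta_i'\le T_s$. Thus \eqref{div2} gives
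$$\sum_{x_i\in Q_L}W_i\le C\Big(|F|+N_Q+\frac{G_s}s+T_s\Big)+\sum_{x_i\in Q_L\setminus Q^-}W_i.$$
By \eqref{variance} and Lemma \ref{lem:corr}, both $F$ and the last sum are $o(|Q_L|)$ in probability. By Lemmas \ref{lem:density} and \ref{lem:pairs}, and since $\lambda\le C\Pi$, we have $N_Q+G_s/s\le C\Pi|Q_L|$ with high probability. Apply Markov's inequality to $T_s$. For an absolute constant $C$, independent of $s$,
$$\limsup_{N\to\infty}\ \mathbb P\Big(\sum_{x_i\in Q_L}W_i>C\Pi|Q_L|\Big)\le C_0\,s|\ln s|.$$
Let $s\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:random}]
Given $\epsilon>0$, choose finitely many disjoint cubes $Q$ with $\overline Q\subset D$ that cover $D$ up to a set $D'$ of measure less than $\epsilon$, and such that
$$\frac12\int_Dh\le\sum_Q|Q|\inf_Qh\le\sum_Q|Q|\sup_Qh\le2\int_Dh.$$
Lemma \ref{lem:density} gives \eqref{ra}. Together with Proposition \ref{prop:kepler}, it also gives $\int_{Q_L}f\le C(\lambda_*-\lambda)|Q_L|$ with high probability. Since $f\le1$ on $LD'$, we obtain \eqref{rb} by taking $\epsilon$ small.

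By Lemma \ref{lem:hardy}, the cubes contribute at most $C\Pi H$ to the left side of \eqref{rc}, with high probability. By Lemma \ref{lem:corr}, the probability that $LD'$ contributes more than $\Pi H$ is at most $C_0(\epsilon+1/L)\sup h/\int_Dh$. Let $N\to\infty$ and then $\epsilon\to0$. In view of \eqref{compare}, this proves \eqref{rc}.
\end{proof}

\section{Proof of Upper bounds and Lower bounds}\label{sec:main}

Define $h\in C^\infty(\overline D)$ by $h(y/L)=|e(\bU)(y)|^2$. This function does not depend on $N$, and $H=L^3\int_Dh=\E[\bU]$.

\subsection{Upper bound in Theorem \ref{thm1}}
Apply \eqref{rc} to $h$ and to the constant function $1$. By Proposition \ref{prop:upper}, with high probability,
$$\E[\bu]-\E[\bU]\le\frac{C\lambda}{\lambda_*-\lambda}\big(\E[\bU]+C_0L\big).$$
Since $\E[\bU]$ is a fixed positive multiple of $L^3$, this is the upper bound in \eqref{main}.

\subsection{Lower bound in Theorem \ref{thm1}}
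We have $e(\bu-\bU)=-e(\bU)$ on the particles. By \eqref{orth} and \eqref{ra}, with high probability,
\begin{equation}\label{low1}
\E[\bu]-\E[\bU]\ge\sum_i\int_{D_i}|e(\bU)|^2\ge\sum_ih(x_i/L)-C_0L^2\ge c\lambda\,\E[\bU].
\end{equation}

Next let $\bar\bu$ be given by Proposition \ref{prop:strain}. By \eqref{orth}, an integration by parts, and \eqref{strain1},
\begin{align*}
\E[\bU]&=\int_\Lambda e(\bU):e(\bar\bu)+\int_\Lambda\big(\nabla\cdot e(\bU)\big)\cdot(\bar\bu-\bu)\\
&\le C\E[\bu]^{1/2}\Big(\int_\Lambda f\,|e(\bU)|^2+C_0L\Big)^{1/2}.
\end{align*}
By \eqref{rb}, there is an absolute constant $C_1$ such that, with high probability,
\begin{equation}\label{low2}
\E[\bU]\le C_1(\lambda_*-\lambda)\,\E[\bu].
\end{equation}
If $C_1(\lambda_*-\lambda)\le1/2$, then \eqref{low2} gives $\mu_{\rm eff}/\mu-1\ge\big(2C_1(\lambda_*-\lambda)\big)^{-1}$. Otherwise $\lambda_*-\lambda\asymp1$, and \eqref{low1} gives the lower bound in \eqref{main}. This completes the proof of Theorem \ref{thm1}. \qed

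\section{Proof of Theorem \ref{thm3}}\label{sec:SE}

Part (i) follows from \eqref{compare} and Theorem \ref{thm1}. The product $rM$ is invariant under dilation, and Theorem \ref{thm1} gives $\mu_{\rm eff}/\mu\asymp(\lambda_*-\lambda)^{-1}$. So for (ii) it suffices to show that $\mu M\asymp\lambda_*-\lambda$ for particles of radius one.

Let $\bv\in\mathcal A[0]$, and extend the field $\bar\bv$ of Proposition \ref{prop:strain} by zero. The identity $\Delta\bar\bv=2\nabla\cdot e(\bar\bv)-\nabla\operatorname{tr}e(\bar\bv)$ gives
$$|\bar\bv(x)|\le C\int_\Lambda\frac{|e(\bar\bv)(y)|}{|x-y|^2}\,dy.$$
Average over $D_k$, and use the Cauchy--Schwarz inequality, \eqref{strain1} and \eqref{strain2}. We obtain
$$\mu\|M_k\|\le C\int_\Lambda\frac{f(y)}{(1+|y-x_k|)^4}\,dy.$$
The kernel has a bounded integral in $y$ and a bounded sum in $k$. Hence, by \eqref{intf}, every configuration with $N$ large satisfies
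$$\mu M\le C\min\Big\{1,\ \frac1N\int_\Lambda f\Big\}\le C\min\Big\{1,\ \frac{\lambda_*-\lambda}\lambda\Big\}\le C(\lambda_*-\lambda).$$

For the opposite inequality, let $k$ be a particle that is not attached to the wall, and let $K(k)$ be its group. Lemma \ref{lem:aux}, with ${\bf V}$ a constant unit vector, gives $\mu\|M_k\|\ge c/W(K(k))$. At most $C_DL^2$ particles are attached, and this is less than $N/2$ for large $N$. By \eqref{rc} with $h=1$, with high probability,
$$\sum_kW(K(k))\le C\sum_iW_i\le\frac{CN}{\lambda_*-\lambda}.$$
The Cauchy--Schwarz inequality now gives
$$\mu M\ge\frac cN\cdot\frac{(N/2)^2}{\sum_kW(K(k))}\ge c(\lambda_*-\lambda).$$
This proves Theorem \ref{thm3}. \qed

\end{document}
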